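# A combination theorem for complexes of relatively hyperbolic groups, without acylindricity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the combination theorems of Bestvina–Feighn and Mj–Reeves, with their converses, from trees to bases of any dimension. Let a group act cocompactly on a Gromov hyperbolic CAT(0) complex, with hyperbolic cell stabilizers and quasiconvex inclusions. We show that the group is hyperbolic if and only if hallways flare. We also give a necessary and sufficient condition when the stabilizers are relatively hyperbolic. Both results follow from theorems about graphs of spaces over a hyperbolic graph.

## 1. Introduction

Mj and Reeves [MR] proved that a tree of relatively hyperbolic spaces, with type-preserving quasi-isometric edge maps, is relatively hyperbolic if and only if two flaring conditions hold. The best previous results of this kind fall into three groups.

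* **Trees.** The hyperbolic case is due to Bestvina–Feighn [BF], with a converse by Gersten [Ge]. Kapovich–Sardar [KS] weakened the flaring hypothesis. Other relative versions include those of Dahmani [Da], Alibegović [Ab] and Gautero [Ga].
* **Bundles.** Mj–Sardar [MS] allow any hyperbolic base. They require the edge maps to be quasi-isometries and the barycentre maps of the fibres to be coarsely onto. Krishna [Kr] gave a relative version, and Halder [Ha] treated trees of such bundles. Bundles with improperly embedded fibres and suitable sections are treated in [DDLRS].
* **Acylindrical complexes.** Martin [Ma] treated complexes of hyperbolic groups with hyperbolic CAT(0) development, and Martin–Osajda [MO] gave a combinatorial analogue. Relative versions are due to Pal–Paul [PP] and Alizadeh [Al]. All assume a form of acylindricity, which already excludes fibred 3-manifolds.

M. Kapovich [K, Problem 90] asked for an extension of the Bestvina–Feighn theorem to complexes of groups; see also the introduction of [Ha]. To our knowledge, this was open outside the cases above.

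**What is new.** Theorem C answers the question for complexes with hyperbolic CAT(0) development, in all dimensions, and also in the relatively hyperbolic setting. It replaces the acylindricity hypothesis of Martin and Alizadeh by a necessary and sufficient condition. It is deduced from two theorems about spaces. Theorem B contains the Mj–Reeves theorem as the case where the base is a tree. Theorem A contains the combination theorems of [BF], [MS] and [Ha], and removes the barycentre hypothesis from the last two. We do not construct boundaries, and we do not cover the setting of [DDLRS].

## 2. Statements

Graphs have edges of length 1, and paths are edge paths. A δ-hyperbolic graph has δ-slim triangles and satisfies the four-point inequality with constant δ. Logarithms are to base 2. Fix δ and $K\ge1$.

### Graphs of spaces

Let $B$ be a connected simplicial δ-hyperbolic graph, not necessarily locally finite. Fix a family of *good paths* in $B$ (compare [MO, §2.3]) such that:

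* the family is closed under reversal and under taking subpaths;
* any two vertices are joined by a good path;
* a good path from $a$ to $b$ has length at most $Kd_B(a,b)$.

In particular, good paths are embedded uniform quasigeodesics.

A *graph of spaces* over $B$ consists of nonempty connected graphs $F_b$ and $F_e$ for the vertices and edges of $B$, and $K$-Lipschitz maps of vertex sets $f_{e,b}:F_e\to F_b$ for $b\in e$. The *total space* $X$ is the disjoint union of the *fibres* $F_b$, whose edges are called *vertical*, together with a *horizontal* edge from $f_{e,a}(x)$ to $f_{e,b}(x)$ for each $e=ab$ and each vertex $x\in F_e$.

Write $\pi:X\to B$ for the projection, $d$ for the metric of $X$, and $d_b$ for that of $F_b$. A *lift* of a path γ is a path in $X$ that projects to γ once its vertical edges are ignored. We use three conditions.

**(Fill)** Every loop of length at most $n$ in $B$ bounds a van Kampen diagram whose number of faces is bounded in terms of $n$, and in which each face boundary has a closed lift of length at most $K$.

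**(Lift)** There is a function θ such that, whenever $d(x,y)\le r$, every good path from $\pi x$ to $\pi y$ has a lift from $x$ to $y$ of length at most $\theta(r)$.

**(Hyp)** All $F_b$ and $F_e$ are δ-hyperbolic, and the $f_{e,b}$ are $(K,K)$-quasi-isometric embeddings.

For trivial paths, (Lift) says that the fibres are uniformly properly embedded. We will see that (Fill) and (Lift) are automatic for trees of spaces, for metric bundles, and for cocompact actions on CAT(0) complexes.

A *ρ-section* over a good path $(b_i)$ is a sequence of vertices $x_i\in F_{b_i}$ with $d(x_i,x_{i+1})\le\rho$. A *ρ-hallway* is a pair of ρ-sections $(x_i),(y_i)$ over the same good path. Its *widths* are $w_i=d_{b_i}(x_i,y_i)$.

* $X$ **flares** if there are $\lambda>1$ and $m\ge1$ such that for every ρ there is $M\ge1$ with this property: each ρ-hallway over $(b_{-m},\dots,b_m)$ with $w_0\ge M$ has $\max(w_{-m},w_m)\ge\lambda w_0$.
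* $X$ **weakly flares** if for every ρ there is $M\ge 1$ such that for every $D$ there is $m\ge1$ with this property: each ρ-hallway over $(b_{-m},\dots,b_m)$ with $w_0\ge M$ has $\max(w_{-m},w_m)\ge D$.

The first is the condition of [BF], with a hallway recorded by its two sides. The second is modelled on [KS].

**Theorem A.** *Assume (Fill), (Lift) and (Hyp). The following are equivalent: $X$ is hyperbolic; $X$ flares; $X$ weakly flares.*

### The relative theorem

Let $Y$ be a connected graph and $\mathcal H$ an indexed family of nonempty vertex sets. The coned-off graph $\hat Y$ has, for each $H\in\mathcal H$, a new *cone vertex* $v_H$ joined to every vertex of $H$. We say $Y$ is *hyperbolic relative to* $\mathcal H$ if $\hat Y$ is hyperbolic and there is a function φ such that

$$x,y\in H\text{ joined in }\hat Y\setminus\{v_H\}\text{ by a path of length}\le n\quad\Longrightarrow\quad d_Y(x,y)\le\varphi(n).\tag{1}$$

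This is the metric form of Bowditch's fineness [Bo]. When $\hat Y$ is hyperbolic, it is equivalent to the bounded penetration property used in [MR]. Indeed, short embedded loops are quasigeodesic bigons, and conversely Lemma 11 below applies to any quasigeodesic bigon.

**(Rel)** Each $F_b$ and $F_e$ is hyperbolic relative to a family $\mathcal H_b$ or $\mathcal H_e$, with the same δ and φ. Each $f_{e,b}$ sends every member of $\mathcal H_e$ into a specified member of $\mathcal H_b$. The induced maps $\hat F_e\to\hat F_b$ are $(K,K)$-quasi-isometric embeddings.

The coned-off spaces then form a graph of spaces satisfying (Hyp), with total space $\hat X\supset X$. The *cone loci* $T_\alpha$ are the components of the subgraph of $\hat X$ spanned by the cone vertices. Let $C_\alpha\subset X$ be the union of the sets $H$ with $v_H\in T_\alpha$.

**(Conv)** If $v,v'\in T_\alpha$, every good path from $\pi v$ to $\pi v'$ lifts to a path in $T_\alpha$ from $v$ to $v'$.

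The cone loci **diverge** if, for each $D$, the sets $T_\alpha\cap N_D(T_\beta)$ with $\alpha\ne\beta$ have uniformly bounded diameter in $\hat X$.

**Theorem B.** *Assume that $X$ satisfies (Fill), (Lift), (Rel) and (Conv). Then $X$ is hyperbolic relative to $\{C_\alpha\}$ if and only if $\hat X$ flares (equivalently, weakly flares) and the cone loci diverge.*

### Complexes of groups

Let Σ be a piecewise Euclidean or piecewise hyperbolic simplicial complex that is CAT(0) and Gromov hyperbolic. Let $G$ act by simplicial isometries, with finitely many orbits of simplices. Assume that each stabilizer $G_\sigma$ is finitely generated and fixes σ pointwise.

Let $B$ be the 1-skeleton of the barycentric subdivision, so that its vertices are the simplices of Σ. The good paths are the *itineraries* of geodesic segments of Σ, that is, the sequences of open simplices they meet. Over each vertex and edge of $B$, place equivariantly a Cayley graph of its stabilizer, and choose equivariant maps $f_{e,b}$. Then $G$ acts freely and cocompactly on the total space $X$. So $X$ is locally finite and quasi-isometric to $G$.

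**Theorem C.**

1. *Suppose each $G_\sigma$ is hyperbolic, and $G_\tau$ is quasiconvex in $G_\sigma$ for $\sigma\subset\tau$. Then $G$ is hyperbolic if and only if $X$ flares.*
2. *Suppose each $G_\sigma$ is hyperbolic relative to a finite collection of infinite subgroups. For $\sigma\subset\tau$, suppose $G_\tau$ is a full relatively quasiconvex subgroup of $G_\sigma$ with the induced peripheral structure. Let $P_1,\dots,P_k$ represent the maximal parabolic subgroups of the $G_\sigma$, up to commensurability and conjugacy in $G$. Then $G$ is hyperbolic relative to the indexed family of commensurators $(\mathrm{Comm}_G(P_i))_i$ if and only if $\hat X$ flares and the cone loci diverge.*

*In both parts, "flares" may be replaced by "weakly flares".*

Here *full* means that $P\cap G_\tau$ is finite or of finite index in $P$, for each maximal parabolic $P<G_\sigma$. The infinite intersections form the induced structure. The space $\hat X$ is obtained by coning off the peripheral cosets, as specified in §7.

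### Outline and conventions

We first show that a loop with boundedly many horizontal edges and geodesic vertical sides factors coarsely through a tree. We then shrink the vertical edges by a large factor. The tree structure and flaring make the shrunken space hyperbolic up to an arbitrarily large scale, with a fixed constant. Gromov's local-to-global theorem finishes the proof.

The word *uniform* and the notation $O(\cdot)$ refer to constants depending only on the constants and functions in the hypotheses. A constant written $C(r)$ may also depend on $r$.

## 3. Polygons are tree-like

In §§3–5 we assume (Fill), (Lift) and (Hyp). Lemma 1(a) uses only the quasi-isometric embedding condition, and Lemma 2 does not use (Lift). Put $\Lambda=K^2$.

**Lemma 1.**

(a) *A path of length at most $r$ that projects into a subtree of $B$ can be replaced by a lift of the corresponding reduced path, with the same endpoints and length at most $C(r)$.*

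(b) *Let $x,y\in F_a$ and $x',y'\in F_b$, with $d(x,x'),d(y,y')\le r$. If a good path of length $k$ joins $a$ to $b$, then $d_b(x',y')\le\Lambda^kd_a(x,y)+C(r)$.*

*Proof.* Suppose two horizontal edges over the same edge have endpoints at fibre distance $t$ on one side. Then their other endpoints are at fibre distance at most $\Lambda(t+K)$. For (a), use this to remove the backtracks of the projection one at a time. For (b), apply it $k\le Kr$ times along the two lifts given by (Lift). ∎

An *$n$-path* is a concatenation of at most $n$ pieces, each a horizontal edge or a geodesic in a fibre. An *$n$-gon* is a closed $n$-path.

**Lemma 2.** *Every $n$-gon $c$ bounds a disc diagram in $X$ with at most $C(n)$ faces, of three kinds:*

* *cells: closed lifts of length at most $K$ supplied by (Fill);*
* *strips: loops formed by two horizontal edges over an edge $e$ and the two images of a geodesic in $F_e$;*
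* *vertex faces: loops in one fibre, made of at most $C(n)$ uniform quasigeodesics.*

*Every vertical edge of the diagram lies on a vertex face.*

The image of a path in $F_e$ is formed by joining the images of consecutive vertices by paths of length at most $K$.

*Proof.* Take the diagram Δ for $\pi c$ given by (Fill). It has boundedly many faces, edges and vertices. Choose a short closed lift of each face boundary.

Each edge of Δ, lying over $e$ say, has two sides. Each side receives a horizontal edge, from a chosen lift or from $c$. Join the two corresponding vertices of $F_e$ by a geodesic.

Now thicken each edge of Δ to the resulting strip, and each vertex to a disc. The boundary of such a disc alternates between sides of strips and vertical subpaths of the chosen lifts or of $c$. ∎

Every loop is an $n$-gon for some $n$, and strips and vertex faces can be filled by loops of length $O(1)$. Hence

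$$\pi_1(X)\text{ is normally generated by loops of length }O(1).\tag{2}$$

**Lemma 3.** *For every $n$-gon $c$ there is a map $g$ from its cyclically ordered vertex positions to the vertices of a tree such that:*

* *consecutive positions have equal or adjacent images;*
* *if $g(i)=g(j)$, then $d(c(i),c(j))\le C(n)$.*

The proof combines the finite union argument for asymptotic dimension [BD] with an idea of Fujiwara–Whyte [FW].

*Proof.* Take the diagram of Lemma 2. For each vertex face, join every two corners by a fibre geodesic. Let $Y\subset X$ consist of the vertices on these geodesics and on all face boundaries. Then $Y$ is a union of boundedly many uniform vertical quasigeodesics.

Let $P_r(Y)$ be the Rips complex of $Y$ for the metric $d$. For a large enough uniform $r$, every face boundary is null-homotopic in $P_r(Y)$. This is immediate for cells and strips. In a vertex face, use the Morse lemma to replace the sides by geodesics, and then cut the polygon into thin triangles. So $c$ is null-homotopic in $P_r(Y)$.

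We claim that, for every $r$, a union of $k$ uniform vertical quasigeodesics has a 2-colouring in which every monochromatic $r$-chain has diameter at most some $D(k,r)$. An $r$-chain is a sequence with steps of $d$-length at most $r$.

For $k=1$, (Lift) bounds the parameter difference between $r$-close vertices. So it suffices to colour the parameters in long alternating blocks, giving each vertex the colour of its first occurrence.

For $k>1$, colour one quasigeodesic in this way. Colour the remaining vertices by induction, with parameter $r'=D(1,r)+2r$. In a monochromatic $r$-chain, the remaining vertices form an $r'$-chain. Thus $D(k,r)=D(k-1,r')+2r'$ works, proving the claim.

Colour $Y$ accordingly. Form a graph whose vertices are the monochromatic $r$-components, two being adjacent if they contain $r$-close points. A simplex of $P_r(Y)$ meets at most two components, so $P_r(Y)$ maps simplicially to this graph. The image of $c$ is null-homotopic. It therefore lifts to a closed path $g$ in the universal covering tree. ∎

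A *chord* of $c$ is a pair of positions with the same image under $g$. We will use the following consequence of Lemma 3.

**Four-arc property.** *If $c$ is divided into four consecutive arcs, some two opposite arcs are joined by a chord.*

Indeed, the images of the arcs are subtrees. If the first and third are disjoint, the second and fourth both contain the segment between them.

Write $|p|$ for the length of a path and $\operatorname{vert}(p)$ for its number of vertical edges. The point of the next lemma is that the multiplicative constant does not depend on $n$.

**Lemma 4.** *There is a uniform $A$ with the following property. Let $p$ be an $n$-path from $x$ to $y$, and let $r=\operatorname{diam}\pi(p)$. Every good path from $\pi x$ to $\pi y$ has a lift $q$ from $x$ to $y$ with*
$$|q|\le A^{r+1}\operatorname{vert}(p)+C(n).$$

*Proof.* Take a shortest lift $q$. It has at most $Kr+1$ maximal vertical subpaths $q_i$, all fibre geodesics, and $r\le n$. So Lemma 3 applies to $qp^{-1}$, with a constant $C_0=C_0(n)$.

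By minimality and (Lift), a subpath of $q$ whose endpoints are $C_0$-close has length at most $\theta(C_0)$. Write $q=q'q''q'''$ with $|q''|>\theta(C_0)$. Then no chord joins $q'$ to $q'''$, so some chord joins $q''$ to $p$. It follows that every vertex of $q$ is within some $C_1(n)$ of $p$.

Cover the vertices of $p$ by at most $2n+1$ fibre geodesics $p_j$, possibly trivial, with $\sum|p_j|=\operatorname{vert}(p)$. The projections of $q_i$ and $p_j$ are at distance at most $(K+1)r$. By Lemma 1(b), at most
$$\Lambda^{K(K+1)r}|p_j|+C_2(n)$$
vertices of $q_i$ lie within $C_1(n)$ of $p_j$. Sum over $i$ and $j$. ∎

## 4. Flaring

**Lemma 5.** *Suppose $X$ flares. For a ρ-hallway over $(b_0,\dots,b_k)$, and $t=\min(i,k-i)$,*
$$w_i\le\Lambda^m\lambda^{1-t/m}\max(w_0,w_k)+C(\rho).$$

*Proof.* By Lemma 1(b), widths within $m$ steps of an end are at most $\Lambda^m\max(w_0,w_k)+C(\rho)$. So we may assume $t\ge m$ and $w_i\ge M$. By symmetry, assume $w_{i+m}\ge\lambda w_i$. Flaring at $i+m$ then forces $w_{i+2m}\ge\lambda w_{i+m}$, and so on until we are within $m$ of the end. This takes at least $t/m-1$ steps. ∎

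The next lemma uses the idea of subdividing a ladder, as in [MS].

**Lemma 6.** *There is a uniform $\rho_0$ such that for all $\rho,m$ there is an integer $E$ with the following property. Given a ρ-hallway over $(b_{-m},\dots,b_m)$, choose fibre geodesics $I_i=[x_i,y_i]$. Through each vertex $u\in I_0$ at distance at least $E$ from both ends there is a $\rho_0$-section $(u_i)$ with $u_i\in I_i$. These can be chosen so that each map $u\mapsto u_i$ is weakly monotone.*

*Proof.* By (Lift), the edge $e=b_0b_1$ has lifts of length at most $\theta(\rho)$ from $x_0$ to $x_1$ and from $y_0$ to $y_1$. Join the corresponding vertices of $F_e$ by a geodesic. Its two images are uniform quasigeodesics, with endpoints within $\theta(\rho)$ of those of $I_0$ and $I_1$.

By slimness of quadrilaterals, each vertex of $I_0$ outside end segments of length $C(\rho)$ is therefore $O(1)$-close in $X$ to a vertex of $I_1$. By Lemma 1(b), this defines a uniform quasi-isometric embedding of a subinterval of $I_0$ into $I_1$. Such a map is monotone on sufficiently separated points. Its running maximum or minimum is thus a weakly monotone map at distance $O(1)$ from it.

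Again by Lemma 1(b), vertices far from the ends of $I_0$ go to vertices far from the ends of $I_1$. So for $E$ large we can iterate $m$ times in each direction. ∎

**Proposition 7.** *If $X$ is hyperbolic, it weakly flares. If it weakly flares, it flares.*

*Proof.* A ρ-section satisfies $|i-j|/K\le d(x_i,x_j)\le\rho|i-j|$. Suppose $X$ is hyperbolic and $w_{\pm m}<D$. Then $x_0$ is within some $C=C(\rho)$ of the other section or of one of the geodesics $[x_{\pm m},y_{\pm m}]$. The second case is impossible for $m>K(D+C)$. So $d(x_0,y_i)\le C$ for some $i$, and projecting to $B$ gives $|i|\le KC$. Hence $w_0\le\theta(C+KC\rho)$, a bound independent of $D$. This is weak flaring.

Now suppose $X$ weakly flares. Take an integer $M$ for $\rho_0$, and take $m$ for $D=8M$. Consider a ρ-hallway with $w_0\ge4E+2M$. Lemma 6 gives $\rho_0$-sections through $N+1$ points of $I_0$ spaced $M$ apart, where $NM\ge w_0/2$. Each consecutive pair has width at least $8M$ at one end. By monotonicity,
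$$w_{-m}+w_m\ge8MN\ge4w_0.$$
So $X$ flares with $\lambda=2$, and $m$ is independent of ρ. ∎

## 5. Proof of Theorem A

It remains to show that flaring implies hyperbolicity. Assume $X$ flares. For $s\ge1$, let $X_s$ be $X$ with vertical edges of length $1/s$, and let $d_s$ be its metric. It is bi-Lipschitz to $X$.

Fix $n$. In this section, *bounded* means bounded in terms of $n$, **independently of $s$**. We take $s$ larger than the finitely many such bounds that occur. Constants in $O(\cdot)$ are independent of **both $n$ and $s$**. By (Lift),

$$d(x,y)\text{ bounded}\quad\Longrightarrow\quad d_s(x,y)\le Kd_B(\pi x,\pi y)+1.\tag{3}$$

Let $c$ be an $n$-gon of $X_s$-length at most ℓ, where $2\le\ell\le n$. Fix $g$ and $C=C(n)$ as in Lemma 3. A *bridge* for a chord is a lift of a good path that joins the two ends of the chord and has at most $\theta(C)$ edges. By (Lift), there is a bridge over every good path between the projections of the ends.

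**Lemma 8.** *Let $p$ be an arc of $c$ whose ends $x,y$ form a chord. Every vertex $z$ of a bridge for this chord satisfies $d_s(z,p)=O(\log\ell)$.*

*Proof.* Put $b=\pi z$. By the Morse lemma in $B$, the Gromov product $(\pi x|\pi y)_b$ is at most a uniform μ. Set
$$r=\mu+\delta\lceil\log\ell\rceil+1.$$
We will choose $R\ge r+1$ with $R=O(\log\ell)$. Call a vertex of $p$ *far* if its projection is more than $R$ from $b$. If $x$ or $y$ is not far, (3) finishes the proof. So assume both are far. In particular $\pi x\ne\pi y$.

*Step 1: nested chords.* The path $\pi p$ has at most $\ell+1$ distinct vertices. On them, let ≈ be the equivalence relation generated by the pairs $u,u'$ with $(u|u')_b\ge r$. The iterated four-point inequality shows that distinct equivalent vertices have Gromov product at least $r-\delta\lceil\log\ell\rceil>\mu$. Thus $\pi x\not\approx\pi y$. Also, a far vertex and its neighbours on $p$ have equivalent projections.

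Call a chord $(i,j)$ of $p$, with $i<j$, *essential* if $\pi p(i)\not\approx\pi p(j)$. Suppose $(i,j)$ is essential and both its ends are far. Then $j\ge i+2$, and we find a smaller essential chord as follows.

* If $g(k)=g(i)$ for some $i<k<j$, then one of $(i,k)$ and $(k,j)$ is essential.
* Otherwise $g(i+1)=g(j-1)$, because $g$ is a path in a tree. Then $(i+1,j-1)$ is essential.

Starting with $(x,y)$, we obtain nested essential chords $(i_t,j_t)$ for $0\le t\le N$. Both ends are far for $t<N$, and the last chord has an end $u$ that is not far. The ends of consecutive chords are within $C+1$ of one another in $X$.

*Step 2: crossing the chords near $b$.* Divide the indices $t<N$ into maximal runs during which neither $i_t$ nor $j_t$ passes a horizontal edge of $p$. There are at most $\ell+1$ runs.

Let $(x',y')$ and $(x'',y'')$ be the first and last chords of a run. Choose bridges for them over one good path γ from $\pi x'=\pi x''$ to $\pi y'=\pi y''$. They give a $\theta(C)$-hallway with end widths at most $\operatorname{vert}(p)\le\ell s$.

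Since $(\pi x'|\pi y')_b<r$, the path γ has a vertex $a$ within $r'=r+O(1)$ of $b$. This vertex is at least $R-r'$ from both ends of γ. By Lemma 5, the two bridges have vertices $z',z''\in F_a$ with
$$d_a(z',z'')\le\Lambda^m\lambda^{1-(R-r')/m}\,\ell s+\text{bounded}.$$

List $z$, followed by the points $z',z''$ of the successive runs. Let $z^*$ be the last point of the list. Join the two points of each run by a fibre geodesic. All other consecutive points of the list are at bounded distance in $X$; join them by lifts of good paths of bounded length. This gives a path $p'$ from $z$ to $z^*$ with boundedly many pieces, such that
$$\operatorname{diam}\pi(p')=O(r')=O(\log\ell),\qquad \operatorname{vert}(p')\le\ell^{O(1)}\lambda^{-R/m}s+\text{bounded}.$$
The implied constants do not depend on $R$.

*Step 3: shortening.* By Lemma 4, a good path from $b$ to $\pi z^*$ has a lift $q$ from $z$ to $z^*$ with
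$$|q|\le\ell^{O(1)}\lambda^{-R/m}s+\text{bounded}.$$
Choose $R=O(\log\ell)$ so that the coefficient of $s$ is at most 1. Then $|q|\le2s$, and $q$ has at most $Kr'$ horizontal edges. So $d_s(z,z^*)\le Kr'+2$.

Finally, $d(z^*,u)$ is bounded, so (3) gives $d_s(z^*,u)\le K(R+r')+1$. ∎

**Lemma 9.** *If $c=\xi\eta$ and ξ is an $X_s$-geodesic, then ξ lies within $O(\log\ell)$ of η in $X_s$.*

*Proof.* Let $E-1$ be the bound in Lemma 8. Since ξ is geodesic, a point within $E$ of both halves of ξ at a vertex $u$ is within $2E$ of $u$.

Let $z$ be a vertex of ξ. We may assume it is more than $4E+1$ from both ends. Write $\xi=\xi_1\xi_2\xi_3$, where $\xi_2$ extends between $4E$ and $4E+1$ on each side of $z$. The four-arc property gives two cases.

*A chord joins $\xi_1$ to $\xi_3$.* By Lemma 8, a bridge for it stays within $E-1$ of ξ. It therefore has a vertex $w$ within $E$ of both halves of ξ at $z$, so $d_s(w,z)\le2E$. Lemma 8 for the complementary arc puts $w$ within $E$ of $\xi_1\cup\eta\cup\xi_3$. Since $\xi_1$ and $\xi_3$ are at least $4E$ from $z$, we get $d_s(z,\eta)\le3E$.

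*A chord joins $u\in\xi_2$ to η.* Apply Lemma 8 to both arcs cut off by this chord. Each vertex of a bridge is then within $E-1$ of η, or else within $2E$ of $u$. Taking the first vertex of the former kind gives $d_s(u,\eta)\le3E$. Hence $d_s(z,\eta)\le7E+1$. ∎

**Lemma 10.** *There is a uniform $\delta_1$ such that for every integer $L$ there is $s$ with the following property. Every geodesic triangle in $X_s$ with corners at vertices and sides of length at most $L$ is $\delta_1$-slim.*

*Proof.* We localize standard arguments from [BH, III.H.1.7] and [MM]. Take $s$ as above for $n=50L+50$.

Let the corners be $x,y,w$, and let $u$ be a vertex of $[x,y]$ nearest to $w$. Put $\xi=[w,x]$ and $\eta=[w,u]\cup[u,x]$. By the choice of $u$, every subpath of η has length at most three times the distance between its ends.

Let $z$ be a vertex of ξ maximizing $D=d_s(z,\eta)$, so $D\le L$. On each side of $z$, choose a vertex of ξ at distance between $2D$ and $2D+1$, or the endpoint of ξ if that is closer. Join these two vertices to nearest vertices of η, and close up along η.

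The resulting loop consists of at most five geodesics and has length at most $24D+8$. Vertical subpaths of geodesics are fibre geodesics, so the loop is an $n$-gon. Apart from its side on ξ, it stays at least $D$ from $z$. Lemma 9 gives $D=O(\log(24D+8))$, and hence $D=O(1)$.

Nearest points on η to consecutive vertices of ξ bound subpaths of length at most $6D+3$. These subpaths cover η. Thus $[u,x]$ is uniformly close to $[w,x]$. Likewise $[u,y]$ is uniformly close to $[w,y]$. ∎

We now use the following result of Gromov [Gr, 6.8.M]; see [Co, Theorem A.1] for a proof.

> **Local-to-global theorem.** For all $\delta',\sigma>0$ there is $R$ with the following property. Suppose the fundamental group of a geodesic space is normally generated by loops of length at most σ, and every ball of radius $R$ satisfies the four-point inequality with constant $\delta'$. Then the space is hyperbolic.

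In a $\delta_1$-slim triangle,
$$(x|y)_w\le d_s(w,[x,y])\le(x|y)_w+2\delta_1.$$
So Lemma 10 gives the four-point inequality on balls of radius $L/2-1$, with a constant $\delta'$ independent of $L$. By (2), σ can be chosen independently of $s$. Choose $L>2R+2$, and then choose $s$ by Lemma 10. Then $X_s$ is hyperbolic, and so is $X$. With Proposition 7, this proves Theorem A. ∎

## 6. Proof of Theorem B

Assume the hypotheses of Theorem B. By (Conv), π embeds each $T_\alpha$ in $B$ with bi-Lipschitz constant $K$. In particular, $T_\alpha$ has at most one vertex in each fibre.

The space $\hat X$ satisfies (Hyp), and it satisfies (Fill) using the lifts in $X$. Our first goal is to prove (Lift) for $\hat X$. The metric $d$ is still that of $X$.

**Lemma 11.** *In a δ-hyperbolic graph, let $p$ join two neighbours of a vertex $v$ and avoid $v$. If $p$ is a concatenation of $N$ uniform quasigeodesics, its ends are joined by a path of length at most $C(N)$ avoiding $v$.*

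*Proof.* By slimness of polygons, there is an integer $t=t(N)\ge1$ such that a geodesic joining the ends of any subpath of $p$ lies within $t-1$ of that subpath. The path $p$ visits the ball of radius $t$ about $v$ at boundedly many times. Replace each excursion outside this ball by a geodesic. That geodesic has length at most $2t$ and avoids $v$. ∎

An *α-gate* of a path is an occurrence of an edge with exactly one endpoint in $T_\alpha$. Such an edge is vertical. Its other endpoint, the *foot*, lies in $C_\alpha$.

**Lemma 12.** *The α-gates of an $n$-gon in $\hat X$ can be partitioned into pairs whose feet are at distance at most $C(n)$ in $X$.*

*Proof.* Apply Lemma 2 to $\hat X$. When forming strips, send edges of $F_e$ to paths in $F_b$, and cone edges to cone edges. We pair the gates on each face as follows.

* Cells lie in $X$ and have no gates.
* The gates on the two long sides of a strip correspond, and corresponding feet are adjacent in $X$.
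* A vertex face meets $T_\alpha$ in at most one vertex $v$ of $\hat X$, which it visits boundedly often. Pair the two gates of each excursion from $v$. Their feet are at bounded distance in $F_b$, by Lemma 11 and (1).

Every gate lies on a vertex face, so the diagram has boundedly many gates. Each interior gate has been paired twice, and each boundary gate once. Following the pairings from a boundary gate therefore leads to another boundary gate in boundedly many steps. ∎

**Lemma 13.** *$\hat X$ satisfies (Lift).*

*Proof.* Let $x,y$ be within $r$ in $\hat X$, and let γ be a good path from $\pi x$ to $\pi y$. All bounds below depend only on $r$. After moving each point along at most one vertical edge, we may assume $x,y\in X$.

Follow a geodesic from $x$ to $y$. On first meeting a cone locus, use (Conv) to go within that locus to the last vertex of the geodesic lying on it. This produces a path $p$ of bounded length with exactly two gates for each locus it meets.

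Let $q$ be any lift of γ to $\hat X$ from $x$ to $y$ whose maximal vertical subpaths are fibre geodesics. Apply Lemma 12 to $pq^{-1}$. For each locus met by $p$, either its two gates on $p$ are paired with each other, or both are paired with gates of $q$.

For the loci of the second kind, list the feet of these gates of $q$, in the order given by $p$. Add $x$ at the start and $y$ at the end. This is a list of boundedly many vertices over γ. Consecutive terms are either at bounded distance in $X$, or adjacent to the same cone locus.

By (Lift) for $X$, or by (Conv), consecutive terms are joined by bounded lifts of subpaths of γ or their reverses. So $x$ and $y$ are joined by a bounded path lying over the arc γ. Now apply Lemma 1(a) to $\hat X$. ∎

By Theorem A, flaring, weak flaring and hyperbolicity are now equivalent for $\hat X$.

Let $X^c$ be $X$ coned off along $\{C_\alpha\}$. It is obtained from $\hat X$ by collapsing each $T_\alpha$ to a vertex. An embedded loop ω in $X^c$ gives a loop $\tilde\omega$ in $\hat X$: at each cone vertex, insert a lift of a good path in the corresponding locus.

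**Sufficiency.** Suppose $\hat X$ is hyperbolic and the loci diverge. By (Conv) and the Morse lemma, the loci are uniformly quasiconvex. Coning off uniformly quasiconvex connected subgraphs of a hyperbolic graph gives a hyperbolic graph [KR, Proposition 2.6]. The result here is quasi-isometric to $X^c$, so $X^c$ is hyperbolic.

To verify (1), it suffices to consider an embedded loop ω of length at most $n$ through the cone vertex of $C_\alpha$. The loop $\tilde\omega$ has at most $2n$ uniformly quasigeodesic sides. They are single edges or lie in distinct loci.

Each side is within $C(n)$ of the union of the others. By divergence, it is covered by boundedly many sets of bounded diameter. So $\tilde\omega$ has length bounded in terms of $n$. It has exactly two α-gates, and Lemma 12 bounds the distance in $X$ between their feet. This proves (1).

**Necessity.** Suppose $X$ is hyperbolic relative to $\{C_\alpha\}$, with function ψ in (1).

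Let $v_1,v_2\in T_\alpha\cap N_D(T_\beta)$. On a shortest path from $v_i$ to $T_\beta$, let $x_i$ be the vertex following the last visit to $T_\alpha$. The remainders of the two paths join $x_1$ to $x_2$ in $X^c$, with length at most $2D$, avoiding the cone vertex of $C_\alpha$. So $v_1,v_2$ are within $2D+\psi(2D)$ in $\hat X$. Thus the loci diverge.

To show that $\hat X$ is hyperbolic, we use the linear isoperimetric characterization [BH, III.H.2]: a graph is hyperbolic if and only if its loops can be filled by linearly many loops of bounded length.

A loop of length ℓ in $\hat X$ projects to a loop in $X^c$. The projection bounds a diagram with $O(\ell)$ faces, each mapping to an embedded loop ω of bounded length. By (1) and (Conv), each $\tilde\omega$ has bounded length.

Thicken to discs those vertices of the diagram that map to cone vertices. This fills the original loop by the loops $\tilde\omega$ together with loops inside cone loci, the latter of total length $O(\ell)$. The loci are uniformly hyperbolic, since they embed bi-Lipschitz in $B$. So these remaining loops also have linear fillings. Hence $\hat X$ is hyperbolic, and it flares. ∎

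## 7. Proof of Theorem C

The complex Σ has finitely many shapes. We use two results of Bridson [BH, Chapter I.7]: the graph $B$ is quasi-isometric to Σ, and a geodesic of length $L$ meets $O(L+1)$ open simplices. Open simplices are convex, because straight segments in them are local geodesics. It follows that $B$ is hyperbolic and that itineraries form a family of good paths.

**Lemma 14.** *$X$ satisfies (Fill) and (Lift), for $K$ large enough.*

*Proof.* Coning a loop of length $n$ along CAT(0) geodesics gives an $O(n)$-Lipschitz disc. The cover by open stars of the barycentric subdivision has positive Lebesgue number, since there are finitely many shapes. Simplicial approximation therefore fills the loop with $O(n^2)$ triangles. There are finitely many orbits of triangles, so their boundaries have uniformly short closed lifts. This proves (Fill).

Next, only finitely many itineraries join two given simplices σ and τ. We follow the argument of Martin's finiteness lemma [Ma]. These itineraries have bounded length. So they have finitely many isometry types as chains of closed simplices with face inclusions, where isometries must be the identity on σ and τ. If two itineraries have the same type, transfer a geodesic realizing the first to the second. The result has the same endpoints and length, so it is the same geodesic. Thus the two itineraries agree.

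There are finitely many $G$-orbits of pairs $x,y\in X$ with $d(x,y)\le r$. For each pair, there are finitely many good paths from $\pi x$ to $\pi y$, and each has some lift from $x$ to $y$. Taking the maximum length proves (Lift). ∎

In part (1), quasiconvexity gives (Hyp), and Theorem A applies.

For part (2), let $\mathcal H_e$ consist of the peripheral cosets. Let $\mathcal H_b$ consist of their $R$-neighbourhoods. By cocompactness we can choose $R$ so that $f_{e,b}$ sends each coset into the set belonging to the corresponding maximal parabolic subgroup. Passing to neighbourhoods does not affect relative hyperbolicity.

A relatively quasiconvex inclusion, with the induced peripheral structure, gives a quasi-isometric embedding of coned-off Cayley graphs [Hr, §§9–10]. So (Rel) holds.

The cone vertices are the pairs $(\sigma,P)$ with $P$ maximal parabolic in $G_\sigma$. For $\sigma\subset\tau$, the vertices $(\sigma,P)$ and $(\tau,Q)$ are adjacent exactly when $Q=P\cap G_\tau$. By fullness, the groups occurring in one locus are commensurable.

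Conversely, let $(\sigma,P)$ and $(\tau,Q)$ be any cone vertices with $N=P\cap Q$ infinite. Then $N$ fixes every geodesic from σ to τ, and hence every simplex of any good path $\sigma=\sigma_0,\dots,\sigma_l=\tau$. Starting from $Q_0=P$, we find maximal parabolics $Q_i<G_{\sigma_i}$ containing $N$. At each step we either intersect with the smaller stabilizer, or pass to the containing maximal parabolic of the larger one. Distinct maximal parabolics have finite intersection, so $Q_l=Q$. The good path therefore lifts to a path of cone vertices from $(\sigma,P)$ to $(\tau,Q)$.

This proves (Conv), and identifies the loci with the commensurability classes of these subgroups. So the locus $T_\alpha$ through $(\sigma,P)$ has stabilizer $\mathrm{Comm}_G(P)$. This group acts on $C_\alpha$ with finitely many orbits, since there are finitely many $G$-orbits of cone edges.

The orbit map $G\to X$ thus matches the cosets of the $\mathrm{Comm}_G(P_i)$ bijectively with the $C_\alpha$, up to uniform Hausdorff distance. Such a quasi-isometry preserves both hyperbolicity of the coned-off graph and condition (1). Theorem B completes the proof. ∎

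The following lemma helps in verifying flaring.

**Lemma 15.** *In Theorem C(1), for all $\rho,m$ there is $M$ such that every ρ-hallway of length $2m$ with $w_0\ge M$ lies over a path with infinite pointwise stabilizer.*

*Proof.* By Lemma 6, the path carries at least $w_0-2E$ distinct $\rho_0$-sections. There are finitely many $G$-orbits of $\rho_0$-sections of length $2m$, and hence finitely many orbits of paths carrying one. Each such path with finite pointwise stabilizer carries only finitely many. This bounds $w_0$ over all such paths. ∎

In particular, acylindrical actions flare vacuously. This recovers the hyperbolicity statement of [Ma].

## 8. Special cases and examples

As usual, we replace geodesic spaces by approximating graphs.

**The Mj–Reeves theorem.** Let $B$ be a tree, with geodesics as good paths, and assume the first three hypotheses of [MR]. Then (Fill) is trivial, (Lift) follows from Lemma 1(a), and (Rel) holds. Strict type preservation makes π locally injective on each locus. So each locus maps isomorphically to a subtree, which gives (Conv). Their fourth hypothesis is flaring of $\hat X$.

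Their fifth hypothesis says that hallways bounded by two distinct loci flare with no lower threshold on the width. Given the fourth, this is equivalent to divergence. Indeed, over a tree and by Lemma 13, divergence says exactly that such hallways with end widths at most $D$ have length bounded in terms of $D$.

Their condition gives this bound, because the widths grow geometrically from the middle towards one end. Conversely, suppose $\max(w_{-k},w_k)<2w_0$ with $k$ large. Lemma 5 bounds $w_0$, and hence the end widths, independently of $k$. Divergence then bounds $k$. Thus Theorem B contains both directions of their theorem.

**Bundles.** In a metric graph bundle [MS], take $F_e$ to be either end fibre, and take geodesics as good paths. Every path lifts from every starting point with controlled length. Since the fibres are uniformly proper, a lift can be closed up by a controlled path in the last fibre. This gives (Lift), and it gives (Fill) because $B$ is hyperbolic.

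For trees of bundles [Ha], embedded loops of $B$ lie in the base of a single bundle, and excursions between bundles are removed as in Lemma 1(a). The flaring conditions of both papers imply weak flaring by iteration. So Theorem A gives both theorems without the barycentre hypothesis.

**Neither (Lift) nor (Fill) can be omitted from Theorem A.** Use geodesics as good paths in both examples.

* Let $B$ be the combinatorial horoball over $\mathbb Z$. Put rays over the bottom line, joined by identity maps, and points elsewhere, attached at the origins of the rays. Then (Fill) and (Hyp) hold. Flaring is vacuous, since long geodesics meet a point fibre. But $X$ contains arbitrarily large flat squares.
* Let $X$ be a wedge of circles of lengths $3n+3$, for $n\ge1$. Map it to a wedge of triangles by collapsing three arcs of length $n$ in the $n$th circle. Then (Lift) and (Hyp) hold, and flaring is vacuous. But $X$ is not hyperbolic.

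**A non-acylindrical two-dimensional example.** Tile a closed orientable hyperbolic surface by right-angled pentagons. The 1-skeleton is a union of closed geodesics $c_i$. Let $F$ be free of rank 3, and choose automorphisms $\phi_i$ of $F$. Let $V$ be a hyperbolic group with a malnormal pair of quasiconvex subgroups $F',F''\cong F$; for example, $V=F*F$.

Put trivial groups on the faces, $F$ on the edges and $V$ on the vertices. At each vertex, map one pair of opposite edge groups onto $F'$ and the other pair onto $F''$. Choose the maps so that the monodromy along $c_i$ is $\phi_i$.

The links in the local developments are bipartite graphs without double edges, and their edges have length $\pi/2$. So this complex of groups has a CAT(−1) development [BH, III.C.4.17]. Let $G$ be its fundamental group. We claim that *$G$ is hyperbolic if and only if every $\phi_i$ is atoroidal*, meaning that it has no nontrivial periodic conjugacy class.

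By malnormality, the fixed set of a nontrivial subgroup is empty, a vertex, or a line covering some $c_i$. Such a line is preserved by $F\rtimes_{\phi_i}\mathbb Z$. A periodic conjugacy class therefore gives $\mathbb Z^2<G$.

Conversely, by Lemma 15, flaring need only be checked over these lines. There, each section is close to an $F$-translate of a fixed periodic section. So the widths $j$ periods to either side of the middle are comparable to $|\phi_i^{\pm j}(h)|$ for some $h\in F$. The multiplicative error is uniform, and the additive error depends only on ρ and $j$. If $\phi_i$ is atoroidal, Brinkmann's theorem [Br] gives
$$\max\big(|\phi_i^{j}(h)|,|\phi_i^{-j}(h)|\big)/|h|\longrightarrow\infty\qquad(j\to\infty),$$
uniformly in $h\ne1$. So $X$ flares, and Theorem C applies.

This action is not acylindrical, and the complex is not a tree of bundles. None of the earlier theorems listed in §1 applies to it.
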